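\documentclass[11pt,oneside,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\vep}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\li}{\operatorname{li}}
\renewcommand{\Re}{\operatorname{Re}}

\title[A universal spectral gap for Gibbs measures]{A universal essential spectral gap for Gibbs measures on analytic solenoidal attractors}
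\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study hyperbolic attractors of flows that fiber over an analytic expanding circle map and have an analytic roof function. We prove that, if the roof is not cohomologous to a constant, then the correlations of every Gibbs measure are a finite sum of resonant terms, up to an exponentially small error whose rate is universal. Measured in units of the expansion rate, it depends only on the Frostman exponent of the measure and the H\"older exponent of the potential. It does not otherwise depend on the map, the potential or the roof. We deduce (i) a prime orbit theorem whose relative error exponent depends only on the expansion rates, and (ii) Fourier decay, with a universal exponent, for the Gibbs measures of analytic expanding circle maps that are not smoothly conjugate to linear ones. The prime orbit theorem fails for $C^\infty$ roofs.
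\end{abstract}

\maketitle

\section{Introduction}

Gibbs measures of mixing hyperbolic diffeomorphisms have exponential decay of correlations \cite{Bo}. For flows, the decay depends on the return times to a cross-section, and it can be arbitrarily slow \cite{Po}. The Bowen--Ruelle conjecture predicts exponential decay for every mixing Anosov flow. The main tool for this problem is Dolgopyat's method \cite{D}, which turns the non-integrability of the stable and unstable bundles into contraction of twisted transfer operators; see \cite{BW,St,TZ} for later developments. Daltro and Varandas \cite{DV} used it to treat all Gibbs measures on codimension one attractors with a smooth stable foliation.

These theorems say that some rate exists. The rate they produce depends on the size of the non-integrability and on the scale at which it becomes visible. Some dependence of this kind is unavoidable, since a flow close to a constant suspension has resonances close to the imaginary axis. But these could be finitely many exceptions. The \emph{essential spectral gap} is the width of a strip that contains only finitely many resonances, and it is expected to be governed by the hyperbolicity alone. This leads to the following question.

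\medskip
\noindent{\bf Problem:} \emph{Is there a lower bound for the essential spectral gap of a Gibbs measure that holds for every non-integrable roof function, however degenerate?}
\medskip

The positive results known to us require either a geometric structure or genericity. Tsujii obtained a gap of half the minimal expansion rate for the volume of contact Anosov flows \cite{T2}, and for the absolutely continuous measure of suspensions of $x\mapsto \ell x$ with a generic roof \cite{T1}. A prediction for general weights and generic roofs is made in \cite{FW}. For convex cocompact hyperbolic surfaces, Naud \cite{Na} obtained a gap by Dolgopyat's method. Bourgain and Dyatlov \cite{BD} then proved that it can be chosen to depend only on the dimension of the limit set; an explicit value in dimension $1/2$ is given in \cite{CD}. The proof in \cite{BD} combines the sum-product theorem \cite{Bou} with a non-concentration estimate that comes from the algebra of M\"obius maps. The method has been extended to random matrix products \cite{Li} and to general nonlinear expanding maps \cite{SS,BS}; see also \cite{ARW}. For general maps, however, non-concentration is deduced from Dolgopyat's estimate, so the exponents again depend on the system.

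In this paper we answer the Problem affirmatively for all analytic roofs over all analytic expanding circle maps, and for all Gibbs measures. No genericity is assumed. The main new ingredient is a non-concentration estimate for the slopes of unstable curves (Proposition~\ref{prop:NC}). Its exponent does not depend on the order of the tangencies between these curves.

We should also say what is not proved. We do not settle the Bowen--Ruelle conjecture, and we do not treat flows whose stable foliation is only H\"older continuous. Our constant is not explicit, and we make no claim that it approaches the conjectured optimal value.

The results are stated in Section~\ref{sec:statements}. Section~\ref{sec:geom} introduces the symbolic setting and shows that distinct unstable curves have distinct slopes. Section~\ref{sec:transfer} collects elementary bounds on transfer operators. Section~\ref{sec:NC} is the core of the paper: it contains the non-concentration estimate and the resulting cancellations. The main results are deduced in Section~\ref{sec:decay}.

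\section{Statement of the main results}\label{sec:statements}

Let $T$ be a real-analytic map of $\mathbb S^1=\R/\Z$ of degree $\ell\geqslant2$. Let $B$ be a closed Euclidean ball centered at $0$, possibly reduced to a point, and let $F(x,y)=(T(x),G(x,y))$ be a $C^1$ map of $\mathbb S^1\times B$ to itself. We assume that, for some $\lambda>1$,
\[
T'\geqslant\lambda\qquad\text{and}\qquad \|\partial_yG\|\leqslant\lambda^{-1}.
\]
Given a real-analytic roof $r:\mathbb S^1\to(0,\infty)$, we call the suspension $(\Phi_t)_t$ of $F$ under $r$ an \emph{analytic solenoidal flow}. If $F$ embeds the solid torus in its interior, this is the flow near a suspended Smale--Williams attractor, the model codimension one attractor. If $B$ is a point, it is an expanding semiflow. We say that the flow is \emph{non-integrable} if $r$ is not cohomologous to a constant over $T$. Otherwise the flow is not mixing. The expansion rates of the flow lie between
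\[
\chi=\frac{\log\lambda}{\max r}\qquad\text{and}\qquad \chi^+=\max\frac{\log T'}{r}.
\]

A $T$-invariant probability $\mu$ is a \emph{Gibbs measure of type $(\delta,\theta)$} if it is the equilibrium state of a $\theta$-H\"older potential $\phi$ and $\mu(E)\leqslant C|E|^\delta$ for all intervals $E$. Every Gibbs measure of a H\"older potential has some type $(\delta,\theta)\in(0,1]^2$. It lifts to an $F$-invariant probability $\hat\mu$ and to a flow-invariant probability $\mu^r$. All equilibrium states of H\"older potentials on the attractor arise in this way \cite{Bo,BR}. We call an observable \emph{regular} if it is Lipschitz, together with its first three derivatives along the flow.

\begin{maintheorem}\label{thm:A}
For all $\delta,\theta\in(0,1]$ there is $\vep=\vep(\delta,\theta)>0$ with the following property. Let $(\Phi_t)_t$ be any non-integrable analytic solenoidal flow and let $\mu$ be any Gibbs measure of type $(\delta,\theta)$. Then there are finitely many complex numbers $s_j$ with negative real part such that, for all regular observables $V,W$,
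\[
\int V\cdot W\circ\Phi_t\,d\mu^r-\int V\,d\mu^r\int W\,d\mu^r=\sum_jQ_j(t)e^{s_jt}+O(e^{-\vep\chi t})
\]
as $t\to\infty$, where the $Q_j$ are polynomials depending on $V$ and $W$.
\end{maintheorem}

The numbers $s_j$ and the implied constant depend on the flow and on the measure, but $\vep$ depends only on $\delta$ and $\theta$. The SRB measure has type $(1,1)$, so for it $\vep$ is an absolute constant.

Let $h$ be the topological entropy of the flow, and let $\pi(t)$ be the number of primitive closed orbits of length at most $t$. Write $\li(e^{st})=\int_1^te^{su}\,du/u$.

\begin{maincorollary}\label{cor:B}
For every $\delta\in(0,1]$ there is $\vep>0$ such that every non-integrable analytic solenoidal flow with $\chi\geqslant\delta\chi^+$ satisfies
\[
\pi(t)=\li(e^{ht})+\sum_jm_j\li(e^{s_jt})+O\big(e^{(h-\vep\chi)t}\big).
\]
The sum is finite, $m_j\in\Z$ and $\Re s_j<h$. In particular, $O(e^{(h-\vep\chi)t})$ closed orbits have length exactly $t$.
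\end{maincorollary}

Analyticity cannot be weakened to smoothness here (Proposition~\ref{prop:smooth}). The next statement is the analogue, for analytic circle maps, of the Fourier decay theorem of \cite{BD}.

\begin{maincorollary}\label{cor:C}
For all $\delta,\theta\in(0,1]$ there is $\vep>0$ with the following property. If $T$ is not analytically conjugate to $x\mapsto\ell x$, then every Gibbs measure of type $(\delta,\theta)$ satisfies $\int e^{2\pi inx}\,d\mu(x)=O(|n|^{-\vep})$.
\end{maincorollary}

\subsection*{Comments and ingredients in the proofs}
Theorem~\ref{thm:A} and Corollary~\ref{cor:B} follow from a Dolgopyat estimate with a universal exponent. Cut the circle at a fixed point of $T$ to obtain $I=[0,1]$. For $s=\sigma+ib$ and $u\in C^\theta(I)$ put
\[
P_su(x)=\sum_{T(y)=x}e^{\phi(y)-P(\phi)-sr(y)}u(y),\qquad
\|u\|_{(b)}=\|u\|_\infty+\frac{|u|_\theta}{\max\{1,|b|\}^{\theta}}.
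\]
Here $P(\phi)$ is the pressure and $|u|_\theta$ is the H\"older seminorm.

\begin{maintheorem}\label{thm:D}
For all $\delta,\theta\in(0,1]$ there is $\vep=\vep(\delta,\theta)\in(0,\theta/2)$ with the following property. If $T$ and $r$ are analytic as above, $r$ is not cohomologous to a constant and $\mu$ has type $(\delta,\theta)$, then there are $C,b_0>0$ such that
\[
\|P_s^n\|_{(b)}\leqslant C|b|\,\lambda^{-\vep n}\qquad\text{for all } n\geqslant0,\ |\sigma|\leqslant\vep\chi,\ |b|\geqslant b_0.
\]
\end{maintheorem}

We prove a more general statement, Theorem~\ref{thm:general}, which also applies to Cantor repellers and to smooth systems without flat tangencies.

The difficulty is the following. Analyticity implies that two unstable curves are tangent to order at most $m$, for some $m$. This gives non-concentration of their slopes with an exponent of order $1/m$, and $m$ is not uniformly bounded. To remove it, we consider for each $k$ the exponent $\kappa_k$ that measures how many curves can have the same slope up to order $k$ at one point. Then $\kappa_1\leqslant\dots\leqslant\kappa_m$ and $\kappa_m\geqslant\delta$. If $\kappa_k<\kappa_{k+1}$, most pairs of curves in an extremal family meet transversally at order $k$. A double count in the style of K\H ov\'ari, S\'os and Tur\'an \cite{KST} then gives $\kappa_k\geqslant\delta/3$. Applied at the first strict inequality, this shows that $\kappa_1\geqslant\delta/3$, whatever the value of $m$.

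We then pass to oscillatory integrals using the block decomposition and the sum-product estimate of \cite{BD}. When $T$ is linear its derivative provides no products, and we create them by differencing the phase repeatedly.

\section{Geometric aspects of expanding systems}\label{sec:geom}

Implied constants in $\lesssim$, $\asymp$ and $O(\cdot)$ may depend on the system, the measure and fixed auxiliary parameters. They never depend on words, points, scales or frequencies. The dependence of the exponents will always be tracked.

\subsection{Words, pasts and Gibbs measures}
An \emph{expanding system} consists of $C^\infty$ maps $h_0,\dots,h_{\ell-1}:I\to I$, with $\ell\geqslant 2$ and $0<h_i'\leqslant\lambda^{-1}$, whose images have disjoint interiors. The inverse branches of a circle map are the main example. The system is \emph{linear} if all the $h_i'$ equal the same constant.

For a word $w=w_1\cdots w_n$ write $|w|=n$, $h_w=h_{w_1}\circ\dots\circ h_{w_n}$, $I_w=h_w(I)$ and $\|w\|=|I_w|$. A \emph{function} $g$ on the system is a tuple $(g_i)$ of functions on $I$; on the circle, $g_i=g\circ h_i$. Its Birkhoff sums $g_w$ are defined by
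\begin{equation}\label{eq:cocycle}
g_{vw}=g_w+g_v\circ h_w .
\end{equation}
The function $J$ with $J_i=-\log h_i'$ satisfies $J_w=-\log h_w'$. On the circle, $J=\log T'$. Bounded distortion gives, for smooth $g$ and each $j$,
\begin{equation}\label{eq:dist}
h_w'\asymp\|w\|,\qquad \|vw\|\asymp\|v\|\,\|w\|,\qquad \|h_w'\|_{C^j}\lesssim\|w\|,\qquad\|g_w'\|_{C^j}\lesssim1 .
\end{equation}

A \emph{past} is a left-infinite word $\om=\cdots\om_2\om_1$, and $[w]$ is the set of pasts that end with $w$. The \emph{slope} $g'_\om=\lim_n g'_{\om_n\cdots\om_1}$ is a smooth function on $I$, and
\begin{equation}\label{eq:slope}
\|g_\om'-g_w'\|_{C^j}\lesssim\|w\|\qquad\text{for }\om\in[w].
\end{equation}
For $g=r$ these are, up to sign, the slopes of the strong unstable curves of the flow.

\begin{definition}
A smooth function $g$ is \emph{separated} if, for all $\om\neq\om'$ and all $x\in I$, infinitely many derivatives of $g'_\om-g'_{\om'}$ are non-zero at $x$.
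\end{definition}

Fix a $\theta$-H\"older potential $\phi$ whose Gibbs measure $\mu$ has type $(\delta,\theta)$, and put $\mu_w=\mu(I_w)$. Let $f\in C^\theta(I)$ be the positive eigenfunction given by the Ruelle--Perron--Frobenius theorem, and set $p_w=e^{\phi_w-|w|P(\phi)}\,f\circ h_w/f$. We use the following standard facts \cite{Bo,PP}:
\begin{equation}\label{eq:gibbs}
\begin{gathered}
p_{vw}=(p_v\circ h_w)\,p_w,\qquad p_w\asymp\mu_w,\qquad \mu_{vw}\asymp\mu_v\mu_w,\\
|\log p_w|_\theta\lesssim1,\qquad \int_{I_w}u\,d\mu=\int p_w\cdot u\circ h_w\,d\mu .
\end{gathered}
\end{equation}
Since $\mu$ is invariant, $\nu[w]=\mu_w$ defines a probability $\nu$ on the space of pasts.

\subsection{Adapted partitions}
As in \cite{DV}, we use words of comparable size and varying length. Let $0<\rho<1$. Add letters on the right until $\|w\|\leqslant\rho$ holds for the first time, and call the resulting family $\cC(\rho)$. Adding letters on the left defines $\cD(\rho)$ in the same way. The intervals $I_w$, $w\in\cC(\rho)$, form a partition modulo $\mu$. The cylinders $[w]$, $w\in\cD(\rho)$, form a partition of the space of pasts. In both families $\|w\|\asymp\rho$.

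If two words have comparable sizes and one is a prefix or a suffix of the other, then their lengths differ by $O(1)$. So any family of words with $\|w\|\asymp\rho$ has the following property.
\begin{itemize}
\item[(P)] The intervals $I_w$ have bounded overlap, and so do the cylinders $[w]$. Nested cylinders have comparable measures. An interval of length $L\rho$, with $L\geqslant1$, meets $O(L)$ of the intervals $I_w$.
\end{itemize}

\subsection{Separation on the circle}
Dichotomies of the following kind are due to Ren and Shen \cite{RS} and to Gao and Shen \cite{GS}. We give a proof of the version that we need.

\begin{lemma}\label{le:sep}
Let $T$ be an analytic expanding circle map.
\begin{enumerate}
\item Every analytic $g:\mathbb S^1\to\R$ that is not cohomologous to a constant is separated.
\item Either $J$ is separated, or $T$ is analytically conjugate to $x\mapsto\ell x$.
\end{enumerate}
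\end{lemma}

\begin{proof}
(1) Lift $T$ to $\R$ with $T(0)=0$, so that $h_i(x)=T^{-1}(x+i)$. Identify $\om$ with the $\ell$-adic integer $\sum_j\om_j\ell^{j-1}\in\Z_\ell$. The function $g\circ T^{-n}$ has period $\ell^n$, and
\[
g'_\om(x)=\sum_{n\geqslant1}(g\circ T^{-n})'(x+\om),
\]
where $\om$ is read modulo $\ell^n$ in the $n$-th term. The series converges uniformly on a complex strip around $\R$. Hence $g_\om'$ is analytic and bounded on $\R$, and it has mean zero.

Suppose that $g$ is not separated. Then $g_\om'-g_{\om'}'$ is a polynomial for some $\om,\om'$ with $d=\om'-\om\neq0$. It is bounded and has mean zero, so it vanishes. Since $g'_{\om+j}(x)=g'_\om(x+j)$, we get $g'_{\om+j}=g'_{\om'+j}$ for all $j\in\Z$, and by continuity for all $j\in\Z_\ell$. In particular $g'_{jd}=g'_0$ for all $j\in\Z$.

Let $H$ be the lifted H\"older conjugacy, with $T(H(x))=H(\ell x)$ and $H(0)=0$, and put $\tilde g=g\circ H$. Integrating $g'_0=g'_{jd}$ from $0$ to $H(x)$ gives
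\[
\sum_{n\geqslant1}\Big[\tilde g\Big(\frac x{\ell^n}\Big)-\tilde g(0)\Big]=\sum_{n\geqslant1}\Big[\tilde g\Big(\frac{x+jd}{\ell^n}\Big)-\tilde g\Big(\frac{jd}{\ell^n}\Big)\Big].
\]
For fixed $x$ the right side converges uniformly in $j$. Averaging over $j$ replaces $\tilde g$, in the $n$-th term, by its average over the subgroup of $\R/\Z$ generated by $d/\ell^n$. For some prime $p$ dividing $\ell$, the $p$-adic component of $d$ is non-zero. So this subgroup has order $\gtrsim2^n$, and the average is exponentially close to $\int\tilde g$. Therefore the left side is bounded uniformly in $x\in\R$. Taking $x=\ell^Ny$ with $y\in I$, we see that the Birkhoff sums of $\tilde g-\tilde g(0)$ are bounded. By Liv\v sic's theorem, $g$ is cohomologous to a constant.

(2) If $J$ is not separated, then $J=c+u-u\circ T$ by (1). On $\R$ we have $u(0)-u(x)=\int_0^xJ'_\om$, so $u$ is analytic. Since $e^{u\circ T}T'=e^ce^u$, the normalized primitive of $e^u$ conjugates $T$ to a linear map.
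\end{proof}

\section{Transfer operators}\label{sec:transfer}

Let $r$ be a smooth positive function on an expanding system, and define $\chi$ as before. For $s=\sigma+ib$ the normalized twisted operator is given by
\[
\cL_s^nu=\sum_{|w|=n}p_w\,e^{-sr_w}\,u\circ h_w .
\]
On the circle $\cL_su=f^{-1}P_s(fu)$, so bounds for $\cL_s$ and for $P_s$ are equivalent. Put $M=e^{|\sigma|\max r}$.

\begin{lemma}\label{le:LY}
For $|\sigma|\leqslant\chi$, $b\in\R$ and $n\geqslant0$,
\begin{align}
\|\cL_s^nu\|_{(b)}&\lesssim M^n\big(\|u\|_\infty+\lambda^{-\theta n}\|u\|_{(b)}\big),\label{eq:LY}\\
\|\cL_s^nu\|_\infty&\lesssim M^n\big(\|u\|_{L^1(\mu)}+\lambda^{-\theta n}|u|_\theta\big).\label{eq:sup}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{eq:dist} and \eqref{eq:gibbs}, $\|p_we^{-sr_w}\|_{(b)}\lesssim M^n\mu_w$. Also $|u\circ h_w|_\theta\leqslant\lambda^{-\theta n}|u|_\theta$. Summing over $w$ gives \eqref{eq:LY}. For \eqref{eq:sup}, sum the inequalities $\mu_w|u(h_wx)|\leqslant\int_{I_w}|u|\,d\mu+\mu_w\lambda^{-\theta n}|u|_\theta$.
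\end{proof}

We will use \eqref{eq:sup} in place of the spectral gap of $\cL_0$, which is not universal.

\section{Non-concentration and cancellations}\label{sec:NC}

\subsection{A universal non-concentration exponent}

\begin{proposition}\label{prop:NC}
Let $g$ be separated. Let $p=1$, or let the system be linear and $p\geqslant1$ be any integer. Then, for all $x\in I$, $t\in\R$ and $\eta\in(0,1)$,
\[
\nu\big\{\om:\ |g_\om^{(p)}(x)-t|\leqslant\eta\big\}\lesssim\eta^{\delta/(4p)} .
\]
\end{proposition}

\begin{proof}
Write $\psi_\om=g^{(p)}_\om$ and $\psi_w=g_w^{(p)}$. In both cases \eqref{eq:cocycle} gives
\[
\psi_{\om w}=\psi_w+(h_w')^p\,\psi_\om\circ h_w .
\]
Let $j^k\psi=(\psi,\psi',\dots,\psi^{(k-1)})$. Differentiating, we obtain
\begin{equation}\label{eq:jets}
j^k\psi_{\om w}(x)=j^k\psi_w(x)+A_w(x)\,j^k\psi_\om(h_wx).
\end{equation}
The matrix $A_w(x)$ is triangular and invertible. By \eqref{eq:dist}, $\|A_w(x)^{-1}\|\lesssim\|w\|^{-(p+k-1)}$.

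A \emph{level set of order $k$ and tolerance $\eta$} is a set of the form $\{\om:|j^k\psi_\om(x)-t|\leqslant\eta\}$, with $x\in I$ and $t\in\R^k$. We call it \emph{exact} if $\eta=0$. For any set $\Lambda$ of pasts put
\[
\Lambda^w=\{\om:\om w\in\Lambda\},\qquad Z(\Lambda,\rho)=\sum_{w\in\cD(\rho),\ [w]\cap\Lambda\neq\emptyset}\mu_w .
\]
If $\Lambda$ is an exact level set at $x$, then by \eqref{eq:jets} the set $\Lambda^w$ is an exact level set of the same order at $h_wx$.

\smallskip\noindent\emph{Step 1: the exponents $\kappa_k$.}
The words $vw$, with $w\in\cD(\rho)$ and $v\in\cD(\rho')$, define a partition of the space of pasts and have size $\asymp\rho\rho'$. By (P) and \eqref{eq:gibbs},
\begin{equation}\label{eq:split}
Z(\Lambda,\rho\rho')\asymp\sum_{w\in\cD(\rho)}\mu_w\,Z(\Lambda^w,\rho').
\end{equation}
Let $N_k(\rho)$ be the supremum of $Z(\Lambda,\rho)$ over all exact level sets of order $k$. Then $N_k(\rho\rho')\lesssim N_k(\rho)N_k(\rho')$, and $N_k(\rho)$ is bounded below by a power of $\rho$. By subadditivity there is $\kappa_k\in[0,\infty)$ such that, for every $\alpha>0$,
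\begin{equation}\label{eq:fekete}
\rho^{\kappa_k}\lesssim N_k(\rho)\lesssim\rho^{\kappa_k-\alpha}.
\end{equation}
Clearly $\kappa_k\leqslant\kappa_{k+1}$.

Since $g$ is separated, compactness gives an $m$ such that $j^m\psi_\om(x)\neq j^m\psi_{\om'}(x)$ whenever $x\in I$ and $\om_1\neq\om_1'$. By \eqref{eq:jets} the same holds whenever $\om\neq\om'$. So an exact level set of order $m$ has at most one point. As $\mu_w\lesssim\|w\|^\delta$, this gives
\begin{equation}\label{eq:km}
\kappa_m\geqslant\delta .
\end{equation}

\smallskip\noindent\emph{Step 2: positive tolerance.}
We claim that, for each $k$ and $\alpha>0$, every level set $\Lambda$ of order $k$ and tolerance $\rho^{p+k-1}$ satisfies
\begin{equation}\label{eq:tol}
Z(\Lambda,\rho)\lesssim\rho^{\kappa_k-\alpha}.
\end{equation}
Fix a small $\rho_0$. There is $\eta_0>0$ such that every level set $\Lambda'$ of order $k$ and tolerance $\eta_0$ has $Z(\Lambda',\rho_0)\leqslant N_k(\rho_0)$. Indeed, $\cD(\rho_0)$ has finitely many subfamilies. If all the cylinders of a subfamily meet a common level set of arbitrarily small tolerance, then by compactness they meet a common exact level set.

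By \eqref{eq:jets} there is $C'\geqslant2$ such that $\Lambda^w$ is contained in a level set of tolerance $\eta_0$ whenever $\|w\|\geqslant C'\rho$. A concatenation of $i$ words of $\cD(\rho_0)$ has size at least $(c_1\rho_0)^i$, and its weight is at most $C_1^i$ times the product of their weights. The constants $c_1\leqslant1\leqslant C_1$ do not depend on $\rho_0$. Let $n$ be the largest integer with $(c_1\rho_0)^n\geqslant C'\rho$; we may assume that $n\geqslant1$. Adding one word at a time, we find that the $n$-fold concatenations whose cylinders meet $\Lambda$ have total weight at most $(C_1N_k(\rho_0))^n$. Each of these cylinders is a union of cylinders from $\cD(\rho)$. Hence $Z(\Lambda,\rho)\leqslant(C_1N_k(\rho_0))^n$. Finally,
\[
\frac{\log(C_1N_k(\rho_0))}{\log(c_1\rho_0)}\longrightarrow\kappa_k\qquad\text{as }\rho_0\to0,
\]
so \eqref{eq:tol} follows if $\rho_0$ is small enough.

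\smallskip\noindent\emph{Step 3: if $\kappa_k<\kappa_{k+1}$, then $\kappa_k\geqslant\delta/3$.}
Write $\kappa=\kappa_k$ and $\gamma=\kappa_{k+1}-\kappa_k$. Fix a small $\beta>0$, put $\beta'=\beta/(p+k)$, and take $0<\alpha<\beta'\gamma/4$. For small $\rho$, use \eqref{eq:fekete} to choose an exact level set $\Lambda$ of order $k$, at a point $x$, with $Z(\Lambda,\rho^2)\gtrsim\rho^{2\kappa}$.

Consider the triples $(w,v,v')\in\cD(\rho)^3$ such that both $[v]$ and $[v']$ meet $\Lambda^w$. Give such a triple the weight $\mu_w\mu_v\mu_{v'}$. By \eqref{eq:split}, \eqref{eq:fekete} and the Cauchy--Schwarz inequality, their total weight is
\begin{equation}\label{eq:lower}
\sum_w\mu_wZ(\Lambda^w,\rho)^2\geqslant\frac{\big(\sum_w\mu_wZ(\Lambda^w,\rho)\big)^2}{Z(\Lambda,\rho)}\gtrsim\rho^{3\kappa+\alpha}.
\end{equation}
Call a triple \emph{tangent} if $|\psi_v^{(k)}(y)-\psi_{v'}^{(k)}(y)|\leqslant\rho^\beta/2$ at the point $y=h_wx$. Otherwise call it \emph{transversal}.

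Fix $w$ and $v$. If $(w,v,v')$ is tangent, then by \eqref{eq:slope} the cylinder $[v']$ meets
\[
\Lambda'=\big\{\om\in\Lambda^w:\ |\psi_\om^{(k)}(y)-\psi_v^{(k)}(y)|\leqslant\rho^\beta\big\}.
\]
This set is contained in a level set of order $k+1$ and tolerance $(\rho^{\beta'})^{p+k}$. It is also contained in the exact level set $\Lambda^w$ of order $k$. By \eqref{eq:split}, \eqref{eq:tol} and \eqref{eq:fekete},
\[
Z(\Lambda',\rho)\lesssim Z(\Lambda',\rho^{\beta'})\,N_k(\rho^{1-\beta'})\lesssim\rho^{\kappa+\beta'\gamma-\alpha}.
\]
The possible pairs $(w,v)$ have total weight at most $N_k(\rho)^2$. So the tangent triples have weight $\lesssim\rho^{3\kappa+\beta'\gamma-3\alpha}$, which is negligible compared with \eqref{eq:lower}.

Now fix $v$ and $v'$, and put $D=\psi_v^{(k-1)}-\psi_{v'}^{(k-1)}$. If $(w,v,v')$ is transversal, then the point $y=h_wx\in I_w$ satisfies
\[
|D(y)|\lesssim\rho\qquad\text{and}\qquad|D'(y)|>\rho^\beta/2 .
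\]
The first inequality holds because $[v]$ and $[v']$ meet the same exact level set at $y$. Divide $I$ into intervals of length about $c\rho^\beta$, with $c$ small. Since $\|D''\|_\infty\lesssim1$, we have $|D'|\geqslant\rho^\beta/4$ on each interval that contains such a point. So all these points lie in $O(\rho^{-\beta})$ intervals of length $O(\rho^{1-\beta})$. By (P) there are $O(\rho^{-2\beta})$ possible words $w$, each of weight $O(\rho^\delta)$. Summing over $v$ and $v'$, we see that the transversal triples have weight $\lesssim\rho^{\delta-2\beta}$.

Comparing with \eqref{eq:lower} as $\rho\to0$, we get $3\kappa+\alpha\geqslant\delta-2\beta$. Letting $\alpha$ and $\beta$ tend to zero proves Step 3.

\smallskip\noindent\emph{Step 4: conclusion.}
If $\kappa_1=\kappa_m$, then $\kappa_1\geqslant\delta$ by \eqref{eq:km}. Otherwise, let $k$ be the first index with $\kappa_k<\kappa_{k+1}$. Then $\kappa_1=\kappa_k\geqslant\delta/3$ by Step 3. Since $\nu(\Lambda)\leqslant Z(\Lambda,\rho)$, the proposition follows from \eqref{eq:tol} with $k=1$, $\rho=\eta^{1/p}$ and $\alpha=\delta/12$.
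\end{proof}

\subsection{The sum-product estimate}
For a finite measure $m$ on $\R$, let $K_m(\eta)=(m\times m)\{(x,y):|x-y|\leqslant\eta\}$. We use the following form of Bourgain's theorem \cite{Bou}.

\begin{theorem}[{\cite[Proposition 3.2]{BD}}]\label{thm:BD}
For every $\kappa>0$ there are $k\geqslant1$ and $\tau_1,\tau_2>0$ with the following property. Let $m_1,\dots,m_k$ be measures on $[C_0^{-1},C_0]$ of mass at most $C_0$, and let $|\xi|\geqslant1$. Assume that $K_{m_j}(\eta)\leqslant C_0\eta^\kappa$ for all $j$ and all $\eta\in[C_0|\xi|^{-1},C_0^{-1}|\xi|^{-\tau_1}]$. Then
\[
\Big|\int e^{2\pi i\xi x_1\cdots x_k}\,dm_1\cdots dm_k\Big|\leqslant C(C_0,\kappa)\,|\xi|^{-\tau_2}.
\]
\end{theorem}

We need to allow the factors to be close to zero.

\begin{lemma}\label{le:SP}
For every $\kappa>0$ there are $k\geqslant1$ and $\tau\in(0,1)$ with the following property. Let $m_1,\dots,m_k$ be probabilities on $[-C_0,C_0]$, and let $|\xi|\geqslant1$. Assume that $K_{m_j}(\eta)\leqslant C_0\eta^\kappa$ for all $j$ and all $\eta\in[|\xi|^{-2},|\xi|^{-\tau}]$. Then
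\[
\Big|\int e^{i\xi x_1\cdots x_k}\,dm_1\cdots dm_k\Big|\leqslant C(C_0,\kappa)\,|\xi|^{-\tau}.
\]
\end{lemma}

\begin{proof}
Take $k,\tau_1,\tau_2$ from Theorem~\ref{thm:BD}, and take $\tau<\min\{\tau_1/2,\tau_2/2,1/(2k),\kappa/(4k)\}$. We may assume that $|\xi|$ is large. The set $\{|x|\leqslant|\xi|^{-1/(2k)}\}$ has $m_j$-measure at most $K_{m_j}(2|\xi|^{-1/(2k)})^{1/2}\lesssim|\xi|^{-\kappa/(4k)}$. Split its complement into $O(\log|\xi|)$ dyadic intervals, and rescale each of them linearly onto $[1,2]$.

For each choice of $k$ intervals the new frequency $\xi'$ satisfies $|\xi|^{1/2}\lesssim|\xi'|\lesssim|\xi|$. A scale $\eta\in[|\xi'|^{-1},|\xi'|^{-\tau_1}]$ corresponds, before rescaling, to a scale that is $O(\eta)$ and lies in $[|\xi|^{-2},|\xi|^{-\tau}]$. So Theorem~\ref{thm:BD} applies to each choice. Their total contribution is $\lesssim(\log|\xi|)^k|\xi|^{-\tau_2/2}$.
\end{proof}

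From now on $\kappa=\delta^2/32$, and $k$ and $\tau$ are given by Lemma~\ref{le:SP}. They depend only on $\delta$.

\subsection{Cancellations}

\begin{proposition}\label{prop:osc}
There is $\vep_1=\vep_1(\delta,\theta)\in(0,1)$ with the following property. Assume either that $J$ is separated and $p=1$, or that the system is linear and $p=k$. Let $\Theta:I\to\R$ and $A:I\to\mathbb C$ satisfy $\|\Theta'\|_{C^k}\lesssim1$ and $\|A\|_{C^\theta}\lesssim1$. Then, for $|b|\geqslant1$,
\[
\Big|\int A\,e^{ib\Theta}\,d\mu\Big|\lesssim|b|^{-\vep_1}+\mu\big\{|\Theta^{(p)}|\leqslant|b|^{-\vep_1}\big\}.
\]
\end{proposition}

\begin{proof}
We may assume that $|b|$ is large. We will choose a scale $\rho$ comparable to a negative power of $|b|$, with an exponent that depends only on $k$. Consider the words
\[
w=a_0c_1a_1c_2\cdots c_ka_k,\qquad a_j,c_j\in\cC(\rho),
\]
and put $x_j=h_{a_j}(0)$. The intervals $I_w$ form a partition modulo $\mu$. By \eqref{eq:gibbs},
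\[
p_w(z)=\big(1+O(\rho^\theta)\big)\,p_{a_k}(z)\prod_{j=1}^kp_{a_{j-1}c_j}(x_j),\qquad A(h_wz)=A(x_0)+O(\rho^\theta).
\]
Hence
\begin{equation}\label{eq:blocks}
\int Ae^{ib\Theta}d\mu=\sum_{\mathbf a}A(x_0)\sum_{\mathbf c}\prod_{j=1}^kp_{a_{j-1}c_j}(x_j)\int p_{a_k}(z)\,e^{ib\Theta(h_wz)}\,d\mu(z)+O(\rho^\theta).
\end{equation}
The term indexed by $\mathbf a=(a_0,\dots,a_k)$ is $O(\mu_{\mathbf a})$, where $\mu_{\mathbf a}=\prod_j\mu_{a_j}$ and $\sum_{\mathbf a}\mu_{\mathbf a}=1$. The tuples with $|\Theta^{(p)}(x_0)|<\rho^{1/16}$ have total weight at most $\mu\{|\Theta^{(p)}|\leqslant2\rho^{1/16}\}$, and we discard them. It is enough to show that the remaining terms add up to $O(\rho^{\vep'})$ for some $\vep'=\vep'(\delta)>0$.

\smallskip\noindent\emph{Case 1: $J$ is separated.}
Define $\rho$ by $|b|\rho^{2k+1}=\rho^{-1/4}$. For $a,a'\in\cC(\rho)$, let $m_{a,a'}$ be the distribution of
\[
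\zeta_{a,a'}(c)=\rho^{-2}\,h_{ac}'(h_{a'}(0))\asymp1
\]
when $c\in\cC(\rho)$ is chosen with probability $\mu_c$. We claim that
\begin{equation}\label{eq:coll}
\sum_{a,a'}\mu_a\mu_{a'}K_{m_{a,a'}}(\eta)\lesssim\eta^{2\kappa}\qquad\text{for }\rho\leqslant\eta\leqslant1.
\end{equation}
Put $D=J_{ac}-J_{ac'}$ and $x=h_{a'}(0)$. We must bound the weight of the quadruples $(a,a',c,c')$ with $|D(x)|\lesssim\eta$. Let $\eta_1=\eta^{\delta/4}$.

First fix $a,a',c'$. If $|D'(x)|\leqslant\eta_1$, then by \eqref{eq:cocycle} and \eqref{eq:slope} all the slopes $J'_\om(x)$, $\om\in[c]$, lie in a fixed interval of length $O(\eta_1)$. By (P) and Proposition~\ref{prop:NC}, these words $c$ have weight $\lesssim\eta_1^{\delta/4}=\eta^{2\kappa}$.

Next fix $a,c,c'$. As in Step 3 above, the set where $|D|\lesssim\eta$ and $|D'|>\eta_1$ is covered by $O(1/\eta_1)$ intervals of length $O(\eta/\eta_1)$. The words $a'$ for which $x$ lies in this set have weight $\lesssim\eta_1^{-1}(\eta/\eta_1)^\delta\leqslant\eta^{\delta/2}$. This proves \eqref{eq:coll}.

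Apply Markov's inequality to \eqref{eq:coll} at each dyadic scale, and sum over the scales. After discarding tuples $\mathbf a$ of total weight $O(\rho^{\kappa\tau/9})$, we may assume that
\begin{equation}\label{eq:good}
K_{m_{a_{j-1},a_j}}(\eta)\lesssim\eta^\kappa\qquad\text{for } 1\leqslant j\leqslant k \text{ and }\rho\leqslant\eta\leqslant\rho^{\tau/9}.
\end{equation}

Fix one of the remaining tuples, and write $\zeta_j=\zeta_{a_{j-1},a_j}(c_j)$ and $\mu_{\mathbf c}=\prod_j\mu_{c_j}$. By the Cauchy--Schwarz inequality, the corresponding term of \eqref{eq:blocks} is $O(\mu_{\mathbf a}S^{1/2})$, where
\begin{align*}
S&=\sum_{\mathbf c}\mu_{\mathbf c}\Big|\int\frac{p_{a_k}(z)}{\mu_{a_k}}\,e^{ib\Theta(h_wz)}\,d\mu(z)\Big|^2\\
&\lesssim\iint\Big|\sum_{\mathbf c}\mu_{\mathbf c}\,e^{ib(\Theta(h_wz)-\Theta(h_wz'))}\Big|\,d\mu(z)\,d\mu(z').
\end{align*}
The chain rule and \eqref{eq:dist} give
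\[
b\big(\Theta(h_wz)-\Theta(h_wz')\big)=\xi\,\zeta_1\cdots\zeta_k+O(\rho^{3/4}),\qquad \xi=b\rho^{2k}\,\Theta'(x_0)\,(h_{a_k}z-h_{a_k}z').
\]
The number $\xi$ does not depend on $\mathbf c$. The pairs with $|z-z'|<\rho^{1/16}$ have measure $O(\rho^{\delta/16})$. For all other pairs, $\rho^{-1/8}\lesssim|\xi|\lesssim\rho^{-1/4}$. Then $[|\xi|^{-2},|\xi|^{-\tau}]\subset[\rho,\rho^{\tau/9}]$, so by \eqref{eq:good} Lemma~\ref{le:SP} applies. We conclude that $S\lesssim\rho^{3/4}+\rho^{\delta/16}+\rho^{\tau/8}$, as required.

\smallskip\noindent\emph{Case 2: the system is linear.}
Take $\rho$ to be a power of the common contraction ratio, with $|b|\rho^{k^2}\asymp\rho^{-1/4}$. Then $\cC(\rho)$ consists of all words of a fixed length. Fix $\mathbf a$ and $z$, and put $y_j=h_{c_j}(0)$. Then
\[
h_wz=x_*+\sum_{j=1}^k\rho^{2j-1}y_j,
\]
where $x_*$ does not depend on $\mathbf c$. Choose the words $c_j$ independently, with probabilities proportional to $p_{a_{j-1}c_j}(x_j)$. These probabilities are comparable to $\mu_{c_j}$, and the normalizing factors are comparable to $\mu_{a_{j-1}}$. So it is enough to bound $\mathbb E\,e^{ib\Theta(h_wz)}$.

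Let $(y_j')$ be an independent copy of $(y_j)$. Applying the Cauchy--Schwarz inequality once in each variable, we get
\[
\big|\mathbb E\,e^{ib\Theta(h_wz)}\big|^{2^k}\leqslant\mathbb E\,e^{ib\Delta}.
\]
Here $\Delta$ is the alternating sum of $\Theta$ over the $2^k$ points obtained by choosing $y_j$ or $y_j'$ for each $j$. All these points lie in the interval $I_{a_0}$. Writing $\Delta$ as an iterated integral of $\Theta^{(k)}$, we find
\[
b\Delta=\xi\prod_{j=1}^k(y_j-y_j')+O(\rho^{3/4}),\qquad \xi=b\rho^{k^2}\Theta^{(k)}(x_0).
\]
Here $\rho^{-3/16}\lesssim|\xi|\lesssim\rho^{-1/4}$. For $\eta\geqslant\rho$, each $y_j$ lies in a given interval of length $2\eta$ with probability $O(\eta^\delta)$. So the distribution $m_j$ of $y_j-y_j'$ satisfies $K_{m_j}(\eta)\lesssim\eta^\kappa$ for $\rho\leqslant\eta\leqslant1$. Lemma~\ref{le:SP} gives $\mathbb E\,e^{ib\Delta}\lesssim\rho^{3/4}+\rho^{3\tau/16}$, which completes the proof.
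\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:C}]
By Lemma~\ref{le:sep}, $J$ is separated. Apply Proposition~\ref{prop:osc} with $A=1$ and $\Theta(x)=x$.
\end{proof}

\section{Decay of correlations and closed orbits}\label{sec:decay}

\subsection{Contraction of the twisted transfer operators}

\begin{theorem}\label{thm:general}
For all $\delta,\theta\in(0,1]$ there is $\vep\in(0,\theta/2)$ with the following property. Consider an expanding system that is linear or has $J$ separated, a separated roof $r>0$, and a Gibbs measure of type $(\delta,\theta)$. Then there are $C,b_0>0$ such that $\|\cL_s^n\|_{(b)}\leqslant C|b|\lambda^{-\vep n}$ for all $n\geqslant0$, $|\sigma|\leqslant\vep\chi$ and $|b|\geqslant b_0$.
\end{theorem}

\begin{proof}
Let $|\sigma|\leqslant\chi$, $|b|\geqslant2$ and $\|u\|_{(b)}\leqslant1$. Put $N=\lceil2\log|b|/\log\lambda\rceil$, so that $\lambda^N\asymp b^2$. For $|w|=N$ we have $u\circ h_w=u(h_w0)+O(|b|^{-\theta})$. Expanding the square of $\cL_s^Nu$, we obtain
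\[
M^{-2N}\|\cL_s^Nu\|^2_{L^2(\mu)}\lesssim|b|^{-2\theta}+\sum_{|v|=|w|=N}\mu_v\mu_w\Big|\int A_{v,w}\,e^{ib(r_v-r_w)}\,d\mu\Big|,
\]
where
\[
A_{v,w}=\frac{p_vp_w\,e^{-\sigma(r_v+r_w)}}{\mu_v\mu_wM^{2N}}.
\]
By \eqref{eq:dist} and \eqref{eq:gibbs}, the amplitudes $A_{v,w}$ and the phases $r_v-r_w$ satisfy the hypotheses of Proposition~\ref{prop:osc} uniformly. So the sum is
\[
\lesssim|b|^{-\vep_1}+\int\sum_{v,w}\mu_v\mu_w\,\mathbf 1\big\{|r_v^{(p)}(x)-r_w^{(p)}(x)|\leqslant|b|^{-\vep_1}\big\}\,d\mu(x).
\]
For fixed $x$ and $w$, \eqref{eq:slope} and Proposition~\ref{prop:NC} bound the sum over $v$ by $O(|b|^{-\vep_1\delta/(4p)})$. Since $p\leqslant k$, we get
\[
\|\cL_s^Nu\|_{L^1(\mu)}\lesssim M^N|b|^{-\vep_2},\qquad\text{where } \vep_2=\min\{\theta,\vep_1\delta/(8k)\}.
\]
Also $|\cL_s^Nu|_\theta\lesssim M^N|b|^\theta$ by \eqref{eq:LY}. So \eqref{eq:sup} gives $\|\cL_s^{2N}u\|_\infty\lesssim M^{2N}|b|^{-\vep_2}$. One more application of \eqref{eq:LY} yields
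\[
\|\cL_s^{3N}\|_{(b)}\lesssim M^{3N}|b|^{-\vep_2}.
\]

Put $\vep=\vep_2/18$, which depends only on $\delta$ and $\theta$. If $|\sigma|\leqslant\vep\chi$, then $M\leqslant\lambda^\vep$. Since $|b|^{-\vep_2}\asymp\lambda^{-9\vep N}$, we get $\|\cL_s^{3N}\|_{(b)}\leqslant\lambda^{-3\vep N}$ for all large $|b|$. For $n<3N$, \eqref{eq:LY} gives $\|\cL_s^n\|_{(b)}\lesssim\lambda^{\vep n}\lesssim|b|\lambda^{-\vep n}$. Division of a general $n$ by $3N$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
By Lemma~\ref{le:sep}, either $J$ is separated, or an analytic change of coordinate makes $T$ linear. Such a change preserves the type of $\mu$ and replaces the norms $\|\cdot\|_{(b)}$ by uniformly equivalent ones. It also preserves the bound $T'\geqslant\lambda$, because $\lambda\leqslant\ell$. In both cases $r$ is separated, so Theorem~\ref{thm:general} applies.
\end{proof}

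\subsection{Proof of Theorem~\ref{thm:A}}
We follow the Laplace transform method of \cite{Po}, keeping track of the width of the strip. Let $\vep$ be given by Theorem~\ref{thm:D}, and let $\Omega=\{s:|\Re s|<\vep\chi\}$.

By \eqref{eq:LY} and Hennion's theorem \cite{He}, for $s\in\Omega$ the essential spectral radius of $\cL_s$ on $C^\theta(I)$ is at most $\lambda^{\vep-\theta}<1$. For $\Re s>0$ the spectral radius is less than one. By the analytic Fredholm theorem, $(1-\cL_s)^{-1}$ is meromorphic on $\Omega$. By Theorem~\ref{thm:D} it has finitely many poles in every smaller closed strip, and its $\|\cdot\|_{(b)}$-norm is $O(|b|)$ for large $|b|$.

The only pole on the imaginary axis is $0$. Indeed, suppose that $\cL_{ib}u=u\neq0$. Then $|u|\leqslant\cL_0|u|$, so $|u|$ is constant. By convexity, $e^{-ibr_i}u\circ h_i=u$ for every $i$. Hence $\cL_{ijb}(u^j)=u^j$ for all $j\geqslant1$, and Theorem~\ref{thm:D} forces $b=0$.

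Let $C(t)=\int V\cdot W\circ\Phi_t\,d\mu^r$, where for now $V$ and $W$ are only Lipschitz. Let $r_n$ be the $n$-th Birkhoff sum of $r$. For $z=(x,y)$ put
\[
V_s(z)=\int_0^{r(x)}e^{su}V(z,u)\,du,\qquad W_s(z)=\int_0^{r(x)}e^{-su}W(z,u)\,du .
\]
These functions are Lipschitz uniformly in $s\in\Omega$. Splitting the Laplace transform $\widehat C$ according to the number of returns to the section, we get, for $\Re s>0$,
\[
\Big(\int r\,d\mu\Big)\,\widehat C(s)=R(s)+\sum_{n\geqslant0}\int e^{-sr_n}\,V_s\cdot W_s\circ F^n\,d\hat\mu ,
\]
where $R$ is holomorphic and bounded on $\Omega$.

Define $W_{s,0}(x)=W_s(x,0)$ and $W_{s,j}(x)=W_s(F^j(x,0))-W_s(F^{j-1}(Tx,0))$ for $j\geqslant 1$. Then $W_{s,j}=O(\lambda^{-j})$ and
\[
W_s(F^n(x,y))=\sum_{j=0}^nW_{s,j}(T^{n-j}x)+O(\lambda^{-n}).
\]
Since $|e^{-sr_n}|\leqslant\lambda^{\vep n}$ on $\Omega$, the error terms can be absorbed into $R$. The conditional expectation of $V_s$ given $x$ is
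\[
\bar V_s(x)=\lim_{n\to\infty}\sum_{|w|=n}p_w(x)\,V_s(F^n(h_wx,0)).
\]
It is bounded in $C^\theta(I)$, by \eqref{eq:gibbs} and because the maps $x\mapsto F^n(h_wx,0)$ are uniformly Lipschitz. Summing over $j$ and $n-j$, we obtain
\[
\Big(\int r\,d\mu\Big)\,\widehat C(s)=R(s)+\int\big((1-\cL_s)^{-1}\bar V_s\big)\sum_{j\geqslant0}e^{-sr_j}W_{s,j}\,d\mu .
\]
The last series converges uniformly on $\Omega$. So $\widehat C$ is meromorphic on $\Omega$, its poles are among those of $(1-\cL_s)^{-1}$, and it is $O(|b|)$ for large $|b|$.

Now let $V$ and $W$ be regular. Then $C'''$ is the correlation function of $V$ and the third derivative of $W$ along the flow, so the above applies to it. Up to a polynomial of degree two, $C(t)$ equals
\[
\frac1{2\pi i}\int_{\Re s=\vep\chi/2}e^{st}\,s^{-3}\,\widehat{C'''}(s)\,ds ,
\]
and this integral converges absolutely. Move the contour to a line $\Re s=-c$ that contains no pole, with $\vep\chi/2<c<\vep\chi$. We obtain a polynomial, finitely many terms $Q_j(t)e^{s_jt}$ with $\Re s_j<0$, and an error $O(e^{-ct})$. The polynomial is constant because $C$ is bounded. By ergodicity it equals $\int V\,d\mu^r\int W\,d\mu^r$. This proves Theorem~\ref{thm:A}, with $\vep/2$ in place of $\vep$. \qed

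\subsection{Proof of Corollary~\ref{cor:B}}
We use Ruelle's telescoping argument, as in \cite{PS}. Closed orbits of the flow correspond to periodic orbits of $T$. These correspond to periodic words, except that the fixed point $0$ is coded twice, which changes $\pi(t)$ by at most one.

Take $\phi=-hr$, so that $P(\phi)=0$. Since $P(-J)=0$ and $\chi r\leqslant J$, we have $\chi\leqslant h$. Thus $hr\geqslant\delta\chi^+r\geqslant\delta J$, and $\mu$ has type $(\delta,1)$. Let $\vep=\vep(\delta,1)$ be given by Theorem~\ref{thm:D}.

Let $x_v$ be the fixed point of $h_v$, with $x_\emptyset=0$. The zeta function is
\[
\zeta(s)=\exp\sum_{n\geqslant1}\frac{Z_n(s)}n,\qquad Z_n(s)=\sum_{|w|=n}e^{-sr_w(x_w)}.
\]
It is meromorphic on $\mathbb C$ \cite{Ru}. The flow is mixing by Theorem~\ref{thm:A}, so the only zero or pole of $\zeta$ with $\Re s\geqslant h$ is a simple pole at $h$ \cite{PP}.

Let $|\Re s-h|\leqslant\vep\chi$ and $|b|\geqslant b_0$. For $0\leqslant m\leqslant n$ put
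\[
Z_{n,m}=\sum_{|v|=m}\big(P_{s-h}^{\,n-m}e^{-sr_v}\big)(x_v),
\]
so that $Z_{n,n}=Z_n(s)$ and $Z_{n,0}=(P_{s-h}^n1)(0)$. Let $v^-$ be $v$ without its last letter. Replacing each $x_v$ by $x_{v^-}$ turns $Z_{n,m}$ into $Z_{n,m-1}$. Both points lie in $I_{v^-}$, and $\sum_{|v|=m}\|e^{-sr_v}\|_{(b)}\lesssim\lambda^{\vep m}$. So Theorem~\ref{thm:D} gives
\[
|Z_{n,m}-Z_{n,m-1}|\lesssim b^2\,\lambda^{-\vep(n-m)}\lambda^{\vep m}\lambda^{-m}.
\]
Since $\vep<1/2$, we get $|Z_n(s)|\lesssim b^2\lambda^{-\vep n}$. By Cauchy's estimate, $\zeta'/\zeta$ is holomorphic and $O(b^2)$ for $\Re s\geqslant h-\vep\chi/2$ and large $|b|$.

Let $\Psi$ be the increasing function with $-\zeta'(s)/\zeta(s)=\int e^{-st}\,d\Psi(t)$ that vanishes at $0$. Convolve $\Psi$ with a smooth probability density supported in $[-\eta,\eta]$, and apply Laplace inversion. Move the contour to a line $\Re s=h-c$ that contains no pole, with $\vep\chi/3<c<\vep\chi/2$. The integral over this line is $O(\eta^{-2}e^{(h-c)t})$. Since $\Psi$ is increasing, removing the convolution adds an error $O(\eta e^{ht})$. Taking $\eta=e^{-ct/3}$, we get
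\[
\Psi(t)=\frac{e^{ht}}h+\sum_jm_j\frac{e^{s_jt}}{s_j}+O\big(e^{(h-\vep\chi/9)t}\big).
\]
Here the $s_j$ are the finitely many zeros and poles of $\zeta$ with $h-c<\Re s_j<h$, and $m_j$ is their signed multiplicity. Non-primitive orbits contribute $O(te^{ht/2})$, which is negligible because $\chi\leqslant h$. Partial summation gives the stated formula, with $\vep/9$ in place of $\vep$. Its main terms are continuous in $t$, so the jumps of $\pi$ are bounded by the error term. \qed

\subsection{Smooth roofs}
The last result shows that analyticity is needed.

\begin{proposition}\label{prop:smooth}
Let $T(x)=2x$ and $\alpha>0$. There is a $C^\infty$ roof $r:\mathbb S^1\to[1,2]$, not cohomologous to a constant, such that for infinitely many $t\in\mathbb N$ more than $e^{(h-\alpha)t}$ closed orbits have length exactly $t$.
\end{proposition}

These flows satisfy $\chi\geqslant\frac12\log2\geqslant\frac12\chi^+$. So Corollary~\ref{cor:B} fails for $C^\infty$ roofs with $\delta=1/2$, for every choice of $\vep$.

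\begin{proof}
Fix $N\geqslant3$ with $(\log2)/N<\alpha$. Let $r-1$ be a non-zero bump function supported in $(0,2^{-N})$, with values in $[0,1]$. Then $r(0)=1<\int r\,dx$, so $r$ is not cohomologous to a constant. Also $h\leqslant\log2$.

Let $n$ be a multiple of $N$. Consider the points of period $n$ whose binary expansion has the digit $1$ in every $N$-th position. There are $2^{n(1-1/N)}$ of them, and their orbits avoid $(0,2^{-N})$. At most $2^{n/2+1}$ of them have a smaller period. So at least $(2^{n(1-1/N)}-2^{n/2+1})/n$ primitive closed orbits have length exactly $n$. For large $n$ this exceeds $e^{(h-\alpha)n}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ARW} A. Algom, F. Rodriguez Hertz and Z. Wang, Polynomial Fourier decay and a cocycle version of Dolgopyat's method for self conformal measures, arXiv:2306.01275.

\bibitem{BS} S. Baker and T. Sahlsten, Spectral gaps and Fourier dimension for self-conformal measures with overlaps, arXiv:2306.01389.

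\bibitem{Bou} J. Bourgain, The discretized sum-product and projection theorems, \emph{J. Anal. Math.} 112 (2010) 193--236.

\bibitem{BD} J. Bourgain and S. Dyatlov, Fourier dimension and spectral gaps for hyperbolic surfaces, \emph{Geom. Funct. Anal.} 27 (2017) 744--771.

\bibitem{Bo} R. Bowen, \emph{Equilibrium states and the ergodic theory of Anosov diffeomorphisms}, Lecture Notes in Math. 470, Springer, 1975.

\bibitem{BR} R. Bowen and D. Ruelle, The ergodic theory of Axiom A flows, \emph{Invent. Math.} 29 (1975) 181--202.

\bibitem{BW} O. Butterley and K. War, Open sets of exponentially mixing Anosov flows, \emph{J. Eur. Math. Soc.} 22 (2020) 2253--2285.

\bibitem{CD} A. Cohen and S. Dyatlov, A $1/40$ spectral gap for surfaces with $\delta=1/2$, arXiv:2609.30261.

\bibitem{DV} D. Daltro and P. Varandas, Exponential decay of correlations for Gibbs measures on attractors of Axiom A flows, arXiv:2104.11839.

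\bibitem{D} D. Dolgopyat, On decay of correlations in Anosov flows, \emph{Ann. of Math.} 147 (1998) 357--390.

\bibitem{FW} F. Faure and T. Weich, Global normal form and asymptotic spectral gap for open partially expanding maps, \emph{Comm. Math. Phys.} 356 (2017) 755--822.

\bibitem{GS} R. Gao and W. Shen, Low complexity of optimizing measures over an expanding circle map, preprint, 2022.

\bibitem{He} H. Hennion, Sur un th\'eor\`eme spectral et son application aux noyaux lipchitziens, \emph{Proc. Amer. Math. Soc.} 118 (1993) 627--634.

\bibitem{KST} T. K\H ov\'ari, V. T. S\'os and P. Tur\'an, On a problem of K. Zarankiewicz, \emph{Colloq. Math.} 3 (1954) 50--57.

\bibitem{Li} J. Li, Fourier decay, renewal theorem and spectral gaps for random walks on split semisimple Lie groups, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 55 (2022) 1613--1686.

\bibitem{Na} F. Naud, Expanding maps on Cantor sets and analytic continuation of zeta functions, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 38 (2005) 116--153.

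\bibitem{PP} W. Parry and M. Pollicott, \emph{Zeta functions and the periodic orbit structure of hyperbolic dynamics}, Ast\'erisque 187--188, 1990.

\bibitem{Po} M. Pollicott, On the rate of mixing of Axiom A flows, \emph{Invent. Math.} 81 (1985) 413--426.

\bibitem{PS} M. Pollicott and R. Sharp, Exponential error terms for growth functions on negatively curved surfaces, \emph{Amer. J. Math.} 120 (1998) 1019--1042.

\bibitem{RS} H. Ren and W. Shen, A dichotomy for the Weierstrass-type functions, \emph{Invent. Math.} 226 (2021) 1057--1100.

\bibitem{Ru} D. Ruelle, Zeta-functions for expanding maps and Anosov flows, \emph{Invent. Math.} 34 (1976) 231--242.

\bibitem{SS} T. Sahlsten and C. Stevens, Fourier transform and expanding maps on Cantor sets, \emph{Amer. J. Math.} 146 (2024) 945--982.

\bibitem{St} L. Stoyanov, Spectra of Ruelle transfer operators for Axiom A flows, \emph{Nonlinearity} 24 (2011) 1089--1120.

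\bibitem{T1} M. Tsujii, Decay of correlations in suspension semi-flows of angle-multiplying maps, \emph{Ergodic Theory Dynam. Systems} 28 (2008) 291--317.

\bibitem{T2} M. Tsujii, Quasi-compactness of transfer operators for contact Anosov flows, \emph{Nonlinearity} 23 (2010) 1495--1545.

\bibitem{TZ} M. Tsujii and Z. Zhang, Smooth mixing Anosov flows in dimension three are exponentially mixing, \emph{Ann. of Math.} 197 (2023) 65--158.

\end{thebibliography}
\end{document}
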